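\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\BG}{\overline{B\Gamma}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\title{The Haefliger--Thurston conjecture in a stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Haefliger's classifying space $\BG_n$ of framed $C^\infty$ foliations of codimension $n$ is $(n+k)$-connected as soon as $n\geq 2k^2+8k$. Hence the discrete and the topological group of diffeomorphisms of a closed manifold have the same homology in a range of degrees which tends to infinity with the dimension. This is the conjecture of Haefliger and Thurston in a stable range. It identifies, in that range, the group cocycles and equivariant classes which enter the index theorems for discrete groups of diffeomorphisms, and it shows that the Gelfand--Fuks map is an isomorphism there.
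\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An index formula for an action of a discrete group $\Gamma$ has two topological ingredients. One is a cocycle, which selects the higher index to be computed. The other is a characteristic class of the action, obtained from Lie algebra cohomology by a Gelfand--Fuks map. Here are two instances.

\medskip
\noindent{\it $\Gamma$ acts on a deformation quantization of a symplectic manifold $M$.}

\medskip
\noindent Gorokhovsky, de Kleijn and Nest \cite{GKN} attach a cyclic cocycle $Tr_\xi$ to each class $\xi\in H^k(\Gamma;\mathbb C)$. They construct an equivariant Gelfand--Fuks map and show that the pairing of $Tr_\xi$ with $K$-theory is computed by $\hat A_\Gamma e^{\theta_\Gamma}\xi\in H^*_\Gamma(M)$. In their basic example $M=T^*X$ and $\Gamma$ is a group of diffeomorphisms of $X$.

\medskip
\noindent{\it $\Gamma$ acts on $X$ by diffeomorphisms, and the operator is the hypoelliptic signature operator.}

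\medskip
\noindent Connes and Moscovici \cite{CM} show that the index cocycle comes from the cohomology of the Lie algebra $\mathfrak a_n$ of formal vector fields, $n=\dim X$. See also \cite{PR}.

\medskip
\noindent For these actions on $X$ the universal group is $\Diff(X)^\delta$, the group of all $C^\infty$ diffeomorphisms with the discrete topology. One would like to know which cocycles $\xi$ it carries, and whether the Gelfand--Fuks map accounts for all characteristic classes. Both questions are governed by one space.

\begin{definition}
Let $B\Gamma_n$ be the classifying space of the groupoid of germs of $C^\infty$ diffeomorphisms of $\R^n$. The homotopy fibre of the derivative map $B\Gamma_n\to BO(n)$ is denoted by $\BG_n$. For a topological group $G$, the homotopy fibre of $BG^\delta\to BG$ is denoted by $\overline BG$.
\end{definition}

The Mather--Thurston theorem \cite{Th,Ma3} provides a map
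\begin{equation}\label{MT}
\overline B\Diff_c(\R^n)\longrightarrow\Omega^n\BG_n
\end{equation}
which is an isomorphism in integral homology. For a closed $n$-manifold $X$ it provides a homology isomorphism from $\overline B\Diff(X)$ to the space of sections of a fibration over $X$ with fibre $\BG_n$.

The cohomology of $\mathfrak a_n$ vanishes in degrees $1,\dots,2n$, and Haefliger and Thurston conjectured that $\BG_n$ is $2n$-connected \cite{Th,H2}. Haefliger \cite{H1} proved that it is $n$-connected. Thurston \cite{Th} obtained $(n+1)$-connectivity from the perfectness of diffeomorphism groups; see also \cite{Ma2}. Tsuboi proved that the $C^1$ analogue of $\BG_n$ is contractible \cite{Ts2}. He also obtained higher connectivity in class $C^r$ when $r$ is small compared with $n$ \cite{Ts1}, but these ranges are empty for $r=\infty$. A proof of $(2n-1)$-connectivity was announced in the preprint \cite{Me}. The later accounts \cite{N1,N2} treat the conjecture as open, and \cite{N1} records that even the injectivity of $H_2(B\Diff(X)^\delta)\to H_2(B\Diff(X))$ was unknown. Nothing from \cite{Me} is used here.

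\subsection{The main result}

\begin{theorem}\label{main}
Let $k\geq1$ and $n\geq 2k^2+8k$.
\begin{enumerate}
\item The space $\BG_n$ is $(n+k)$-connected.
\item For every closed $n$-manifold $X$ the map
\[H_i(B\Diff(X)^\delta;\Z)\longrightarrow H_i(B\Diff(X);\Z)\]
is bijective for $i\leq k$ and surjective for $i=k+1$. The same holds for $\Diff_c(\R^n)$.
\end{enumerate}
\end{theorem}

Thus the connectivity of $\BG_n$ exceeds $n$ by at least $\sqrt{n/2}-3$. The conjecture predicts an excess of $n$, which we do not reach. The theorem does prove the prediction in each fixed homological degree for all large dimensions.

\begin{corollary}\label{cor}
Let $k$, $n$ and $X$ be as above and let $\Gamma=\Diff(X)^\delta$.
\begin{enumerate}
\item The Gelfand--Fuks map $H^i(\mathfrak a_n,O(n))\to H^i(B\Gamma_n;\R)$ is an isomorphism for $i\leq n+k$.
\item Let $\Diff(X)$ act continuously on a space $M$, for instance on a point or on $T^*X$. Then $H^i_{\Diff(X)}(M)\to H^i_\Gamma(M)$ is bijective for $i\leq k$ and injective for $i=k+1$.
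\end{enumerate}
\end{corollary}

So in this range the cocycles $\xi$ in the index theorem of \cite{GKN} for $\Diff(X)^\delta$ are exactly the characteristic classes of smooth bundles with fibre $X$.

\begin{example}
Combine Theorem \ref{main} with the computation of Farrell and Hsiang \cite{FH}. In a range of degrees tending to infinity with $n$, the rational cohomology of the abstract group $\Diff_c(\R^n)$ is trivial if $n$ is even. If $n$ is odd, it is polynomial on generators of degrees $4,8,12,\dots$.
\end{example}

\subsection{Structure of the article}\mbox{}

\medskip
\noindent{\bf Section \ref{s2}} reduces the theorem, by induction on $k$, to a statement about gauge groups, that is, groups of maps from $\R^d$ to a diffeomorphism group. Their chains are taken modulo local relations and diffeomorphisms of $\R^d$. We must show that in this quotient $k$-cycles bound when $d$ is large. This is an analogue, for finite integral chains, of Bott's vanishing theorem for forms on the nerve of a Lie group \cite{Bo}. The cutting arguments are variants of Thurston's fragmentation \cite{Th}.

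\medskip
\noindent{\bf Section \ref{s3}} shows that rapidly decreasing infinite series of chains can be summed in the quotient. Infinite products with disjoint supports go back to Mather \cite{Ma1} and are basic in \cite{Ts1,Ts2}. To rearrange a series we realize large diffeomorphisms by a long passage through a region where a flow is very slow. Devices of this kind appear in dynamics in \cite{Tu,BGH}.

\medskip
\noindent{\bf Section \ref{s4}} uses Fourier series and nilpotent approximation to replace a cycle by cycles whose simplices depend, up to rapidly decreasing errors, on only $k+1$ linear functions.

\medskip
\noindent{\bf Section \ref{s5}} uses the remaining directions to make these cycles rapidly decreasing. A telescoping series then proves the main result.

\medskip
\noindent The appendix contains two acyclicity lemmas.

\section{Gauge groups and the local complex}\label{s2}

\subsection{Groups with parameters}

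\begin{definition}
A \emph{parameter space} is a manifold $Z$ with a proper smooth function $\ell\colon Z\to[0,\infty)$ and an equivalence relation on whose classes $\ell$ is constant. We write $G(m,Z)$ for the group of compactly supported diffeomorphisms $(x,z)\mapsto(g(x,z),z)$ of $\R^m\times Z$ such that $g(\cdot,z)=g(\cdot,z')$ whenever $z\sim z'$.
\end{definition}

Any manifold is a parameter space with the trivial relation, and products of parameter spaces are parameter spaces. The relation is exploited only in Proposition \ref{compare}. All other constructions are pointwise in $z$ and therefore respect it.

\begin{notation}
Let $I=[0,1]$ and let $G$ be one of these groups. A \emph{cube} is a smooth map $\sigma\colon I^q\to G$, with supports in one compact set, taken modulo right multiplication by $G$. We normalize it by $\sigma(0)=\id$. It is \emph{degenerate} if it is independent of some coordinate. The complex $C_*(G)$ is generated by the cubes modulo the degenerate ones. We write $d^0_a,d^1_a$ for the faces. We call $G$ \emph{$k$-acyclic} if $H_q(C_*(G))=0$ for $1\leq q\leq k$.
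\end{notation}

We have $C_0(G)=\Z$ and $\partial C_1(G)=0$. The natural equivalences between smooth cubical and simplicial chains commute with right multiplication. So simplices may be used in place of cubes, and the K\"unneth formula holds for products of groups. If $Z$ is a point, $C_*(G(n,Z))$ computes the homology of $\overline B\Diff_c(\R^n)$. We shall prove the following.

\begin{theorem}\label{acyclic}
If $n\geq 2k^2+8k$, then $G(n,Z)$ is $k$-acyclic for every parameter space $Z$.
\end{theorem}

Several chain maps below cut each coordinate interval of a cube into pieces, by a rule which is the same for all coordinates and respects the end points. Interior faces then cancel and degenerate cubes go to degenerate cubes. A smooth path of such rules gives a chain homotopy.

\subsection{Reduction to gauge groups}
For $S\subset\{1,\dots,n\}$ let $G_S\subset G(n,Z)$ be the subgroup preserving the coordinates $x_i$ with $i\notin S$. Thus $G_S=G(|S|,\R^{n-|S|}\times Z)$.

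\begin{proposition}\label{reduce}
Suppose that $G(m,Z')$ is $(k-1)$-acyclic for all $m\geq m_0$ and all $Z'$, and let $n\geq m_0+k$. Then $H_k(C_*(G(n,Z)))$ is generated by cycles of the subgroups $G_S$ with $|S|=m_0+k$.
\end{proposition}

\begin{proof}
Subdivide a given cycle until, for each of its cubes, all maps $\sigma(u)\sigma(u')^{-1}$ are sufficiently $C^1$-close to the identity. For $u^1,\dots,u^n\in I^q$ let $\tilde\sigma(u^1,\dots,u^n)$ be the map whose $i$-th component is the $i$-th component of $\sigma(u^i)$. It is a diffeomorphism, and its formation commutes with right multiplication and with faces.

The cube $\sigma$ is the restriction of $\tilde\sigma$ to the diagonal. For each coordinate $a$, deform the diagonal of the cube with coordinates $(u^1_a,\dots,u^n_a)$ linearly to the edge path which moves these $n$ coordinates one after another. This replaces the cycle by a homologous cycle $z$ in each of whose cubes at most $k$ components vary.

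For a cube $c$ let $S(c)$ be the set of components which vary. Then $c$ is a cube of $G_{S(c)}$, and $S(c')\subset S(c)$ for each face $c'$. Fix $S_0$ with $|S_0|=m_0$. Set $h=0$ in degree $0$. By induction on the dimension, choose for each nondegenerate face $c$ of dimension $1,\dots,k-1$ a chain $hc$ of $G_{S_0\cup S(c)}$ with $\partial hc=c-h\partial c$. If $z=\sum n_cc$, then $z=\sum n_c(c-h\partial c)$, and $c-h\partial c$ is a cycle of $G_{S_0\cup S(c)}$.
\end{proof}

\subsection{The local complex}
Fix $m$ and $Z$ and put $\cH=G(m,Z)$. For a manifold $Y$ let $\cH(Y)$ be the group of smooth maps $Y\to\cH$ with supports in one compact subset of $\R^m\times Z$. Let $\cH_c(Y)=G(m,Y\times Z)$.

A chain of $\cH(Y)$ \emph{vanishes} on an open set $V$ if its restriction is zero in $C_q(\cH(V))$. Its \emph{support} is the complement of the union of all such $V$. It is \emph{locally zero} if its support is empty. A locally zero chain need not be zero.

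\begin{definition}
For $q\geq1$ let $Q_q$ be the quotient of $C_q(\cH_c(\R^d))$ by the locally zero chains and the chains $\phi^*c-c$, where $\phi$ lies in the identity component of $\Diff_c(\R^d)$. With $Q_0=0$ these groups form the \emph{local complex} $Q$.
\end{definition}

All chains on manifolds $Y$ below have positive degree. For a smooth function $\lambda\colon Y\to I$ put
\[\sigma^\lambda(u)(y)=\sigma(\lambda(y)u)(y).\]
This defines an additive operator on chains which does not increase supports. It is the identity on open sets where $\lambda=1$ and zero on open sets where $\lambda=0$. Moreover $(c^\lambda)^\mu=c^{\lambda\mu}$. It need not commute with $\partial$.

A \emph{partition} near a compact set $K\subset Y$ consists of functions $0=\rho_0\leq\dots\leq\rho_N\leq1$ with $\rho_N=1$ near $K$, coordinate balls $B_i$, and functions $\chi_i\in C_c^\infty(B_i,I)$ equal to $1$ near $\supp(\rho_i-\rho_{i-1})$. Put
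\[P_ic=c^{\chi_i\rho_i}-c^{\chi_i\rho_{i-1}}\in C_q(\cH_c(B_i)).\]
The chain
\begin{equation}\label{four}
c^{\rho_i}-c^{\rho_{i-1}}-P_ic
\end{equation}
vanishes on the interior of $\{\chi_i=1\}$ and off $\supp(\rho_i-\rho_{i-1})$. Hence $c-\sum P_ic$ is locally zero if $c$ has support in $K$.

\begin{lemma}\label{integral}
Let $Y$ be an oriented $d$-manifold. There is a unique additive map $\int_Y$ from compactly supported chains of $\cH(Y)$ to $Q$ which kills locally zero chains and which, on $C_*(\cH_c(B))$ for each oriented coordinate ball $B$, is given by the chart. It commutes with $\partial$ and is invariant under orientation preserving diffeomorphisms.
\end{lemma}

\begin{proof}
We must set $\int_Yc=\sum[P_ic]$, each term being transported by its chart. This proves uniqueness, and the formula kills locally zero chains.

Let $P'$ be a second partition, near $K\cup\bigcup\supp\chi_i$. Take it so fine that the closure of every $B'_l$ meeting $\supp\chi_i$ lies in $B_i$. Then $[P_ic]=\sum_l[P'_lP_ic]$. By the disc theorem each nonzero term may be transported by the chart of $B'_l$ instead of that of $B_i$. The operators $P_i$ and $P'_l$ commute, and $\sum_iP_iP'_lc-P'_lc$ is locally zero. So $\sum[P_ic]=\sum[P'_lc]$.

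Any two partitions can be compared with a third in this way, so the integral is well defined. The same comparison shows that it is given by the chart on any coordinate ball. The last two assertions hold for chains in a ball, and hence for all compactly supported chains.
\end{proof}

\begin{lemma}\label{unfold}
Let $\pr\colon\tilde Y\to Y$ be a covering with deck group $\Z$ generated by $\omega$. Let $\lambda\colon\tilde Y\to I$ be smooth. Assume that on each compact set $\lambda\circ\omega^i$ equals $1$ for $i\gg0$ and $0$ for $i\ll0$. Then for a compactly supported chain $c$ on $Y$,
\[\int_{\tilde Y}\big((\pr^*c)^{\lambda\circ\omega}-(\pr^*c)^\lambda\big)=\int_Yc.\]
\end{lemma}

\begin{proof}
Both sides kill locally zero chains, so we may assume that $c$ is a chain of $\cH_c(B)$ for a small ball $B$. Let $\lambda_i$ be the restrictions of $\lambda$ to the successive sheets over $B$. The left side is the finite sum $\sum_i[c^{\lambda_{i+1}}-c^{\lambda_i}]=[c]$.
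\end{proof}

\subsection{Comparison with the diffeomorphism group}
In this subsection we assume that $G(m,Z')$ is $(k-1)$-acyclic for all $Z'$.

\begin{lemma}\label{loczero}
A locally zero $k$-cycle $z$ of $\cH_c(\R^d)$ is a boundary.
\end{lemma}

\begin{proof}
Take a fine partition near a compact set outside which all cubes of $z$ are trivial. At the point $y$, cut each coordinate interval at the points $\rho_i(y)$. This replaces $\sigma$ by the sum, over $\mathbf i=(i_1,\dots,i_k)$, of the cubes
\[\sigma_{\mathbf i}(u)(y)=\sigma\Big(\big((1-u_a)\rho_{i_a-1}(y)+u_a\rho_{i_a}(y)\big)_a\Big)(y).\]
Moving the division points linearly to $(0,\dots,0,1)$ shows that $z$ is homologous to $\sum z_{\mathbf i}$.

The cube $\sigma_{\mathbf i}$ depends on $u_a$ only over $B_{i_a}$. After normalization it is determined by the restriction of $\sigma$ to $\bigcup_aB_{i_a}$. If this union is connected, it is small. Then $z$ vanishes on it, and $z_{\mathbf i}=0$.

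For a nondegenerate cube $\sigma$ let $K_a$ be the closure of the set of $y$ at which $\sigma$ depends on $u_a$. Group the coordinates into the classes generated by the relation $K_a\cap K_b\neq\emptyset$. Call $\sigma$ \emph{split} if there are at least two classes. We have shown that $z$ is homologous to a cycle of split cubes.

If $a$ is alone in its class, the two faces of a split cube in direction $a$ cancel. Every other nondegenerate face is split, and each class of $\sigma$ contains a class of that face. So we may work in a finite complex of split cubes.

Fix a small $\epsilon>0$. For a cube $\sigma$ of this complex with $r$ classes, let $V_1,\dots,V_r$ be the $\epsilon$-neighbourhoods of the corresponding unions of the $K_a$. They are disjoint. Let $\pi_i$ be the endomorphism of $\prod_l\cH_c(V_l)$ which erases the $i$-th factor, and put
\[E(\sigma)=\bigcap_i\ker\pi_{i*}\subset C_*\Big(\prod_l\cH_c(V_l)\Big).\]
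Then $\sigma\in E(\sigma)$, since each $\pi_i\sigma$ is degenerate. Also $E(\sigma')\subset E(\sigma)$ for the faces $\sigma'$ which do not cancel.

The complex $E(\sigma)$ is the image of the idempotent $\prod(1-\pi_{i*})$. By the K\"unneth formula it is equivalent to the tensor product of the reduced complexes of the $\cH_c(V_l)$. So it has no homology in degrees below $rk$, and $rk>k$. We can therefore choose inductively $h\sigma\in E(\sigma)$ with $\partial h\sigma=\sigma-h\partial\sigma$ in dimensions at most $k$. This bounds the cycle.
\end{proof}

\begin{proposition}\label{compare}
If a $k$-cycle $z$ of $\cH_c(\R^d)$ bounds in $Q$, then it bounds in $C_*(G(m+d,Z))$.
\end{proposition}

\begin{proof}
Write $z=\partial w+\sum(\phi_i^*c_i-c_i)+e$ with $e$ locally zero. Choose a proper function $\ell$ on $\R^d$ which vanishes on a ball containing the supports of the $\phi_i$. We construct a contraction in degrees below $k$ which is pointwise in $y$.

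Let $\epsilon_a\sigma$ be the degenerate cube obtained by substituting $u_a=0$. Choose a finite set $L$ of cubes which contains all those in the above formula and is closed under faces and the $\epsilon_a$. Let $L_q$ be its set of $q$-cubes. Make $Z_q=L_q\times\R^d$ a parameter space by declaring
\[(\sigma,y)\sim(\sigma',y')\quad\text{if}\quad\sigma(\cdot)(y)=\sigma'(\cdot)(y')\ \text{ and }\ \ell(y)=\ell(y').\]
There is a tautological cube $\iota_q$ of $G(m,Z_q\times Z)$. Consider cubes of the form $f^*\iota_q$, where $f$ is a smooth map to $Z_q$ preserving $\ell$, and its source is an open subset of $\R^d$ or some $Z_{q'}$. We define $h$ on such cubes, starting from $h=0$ in degree $0$.

Let $1\leq q<k$. The faces of $\iota_q$ are pullbacks of $\iota_{q-1}$ by proper maps which respect the equivalence relations. By induction $\iota_q-h\partial\iota_q$ is a cycle of $G(m,Z_q\times Z)$. Choose a chain $b_q$ bounding it, and put $h'(f^*\iota_q)=f^*b_q$. The cubes of $b_q$ respect the equivalence relation, so this depends only on the cube $f^*\iota_q$. Set $h=h'\circ\prod_a(1-\epsilon_a)$. Then $h$ kills degenerate cubes, commutes with these pullbacks, and satisfies $\partial h+h\partial=1$.

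The operator $\Pi=1-h\partial$ takes our $k$-chains to cycles and fixes cycles. It commutes with restriction and with the $\phi_i^*$. Hence
\[z=\partial w+\sum(\phi_i^*\Pi c_i-\Pi c_i)+\Pi e,\]
and $\Pi e$ is locally zero. By Lemma \ref{loczero}, $\Pi e$ is a boundary.

It remains to see that $\phi^*c$ and $c$ are homologous in $G(m+d,Z)$ for a cycle $c$ of $\cH_c(\R^d)$. Cut off an isotopy from the identity to $\phi$ by a compactly supported function of $x$ and $\ell(z)$, equal to $1$ on a large set. On $c$, the map $\phi$ then acts as conjugation by the end point of a smooth path in $G(m+d,Z)$ starting at the identity. Left multiplication by that path gives the required chain homotopy.
\end{proof}

The next three sections prove the following statement, which needs no inductive hypothesis.

\begin{theorem}\label{local}
If $k\geq1$ and $d\geq3k+6$, every $k$-cycle of $\cH_c(\R^d)$ bounds in $Q$.
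\end{theorem}

\section{Summation of rapidly decreasing chains}\label{s3}

Write $d=p+2$, so that $p\geq3k+4$, and use coordinates $(y,s,t)\in\R^p\times\R\times\R$. Put $\cK=G(m,(0,1)^2\times Z)$. If $\dim Y=p$, a chain of $\cK(Y)$ is also a chain of $\cH(Y\times\R^2)$. We abbreviate $\int_{Y\times\R^2}$ to $\int$.

\begin{notation}
A sequence of numbers indexed by $j$ is \emph{tempered} if it is $O(j^C)$ for some $C$. It is \emph{rapid} if it is $O(j^{-C})$ for every $C$. A sequence of functions has one of these properties if its $C^r$ norm does for each $r$. For cubes we take the norms of $\sigma-\id$ in all variables. The terms of a sequence are required to be supported in one compact set in the variables $x,z,s,t$, and norms are computed in fixed charts there. If each stage of a sequence contains several objects, all bounds are uniform over them.

A sequence of diffeomorphisms is tempered if the derivatives of positive order of its terms and of their inverses are tempered. A \emph{tempered isotopy} is a sequence of isotopies $g^v_j$ of $\R^p$, starting at the identity and supported in a fixed ball, which is tempered in $(v,y)$.
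\end{notation}

By the chain rule, a composite of $O(\log j)$ isotopies from a set which is bounded in $C^\infty$, together with its inverses, is tempered. We also use a diagonal argument: given countably many rapid sequences $\eta^{(r)}_j$, there are $K_j$ such that $1/K_j$ and all $K_j^N\eta^{(r)}_j$ are rapid.

\subsection{A slow flow}\label{slow}
Fix an even function $\chi\colon\R\to I$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For $1\leq K\leq\infty$ let $\phi^u_K$ be the flow of $(\chi+(1-\chi)/K)\partial_s$, and put $\phi_K=\phi_K^1$. For finite $K$ let $\tau_K$ be the time coordinate of this flow, with $\tau_K(0)=0$. Then
\begin{equation}\label{time}
\tau_K\circ\phi_K^u=\tau_K+u,\qquad|\tau_K^{(r)}|\leq C_rK^r\ \ (r\geq1),\qquad\tau_K(s)=s\pm b_K\ \ (\pm s\geq2).
\end{equation}
The number $b_K$ is continuous in $K$ and lies in $[K-1,2K-2]$. After changing $K$ by a bounded factor we may therefore assume that $b_K$ is an integer.

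Fix $\beta\colon\R\to I$, equal to $0$ for $s\leq-1/2$ and to $1$ for $s\geq1/2$. The flow depends smoothly on $1/K$, and $\beta\circ\phi^u_\infty=\beta$. So, in every $C^r$ norm in $(u,s)\in I\times\R$,
\begin{equation}\label{small}
\phi^u_K-\phi^u_\infty=O(1/K),\qquad\beta\circ\phi^u_K-\beta=O(1/K).
\end{equation}

\subsection{Sequences of cubes}
Let $(\sigma_j)_{j\geq1}$ be a rapid sequence of cubes of $\cH_c(\R^{p+1}\times(0,1))$, trivial outside a fixed compact set. Translate $\sigma_j$ by $j$ in the variable $t$ and take the product. The result is flat at $t=\infty$, so it is a cube on $\R^{p+1}\times\R P^1$. Denote its integral by $\Sigma_0(\sigma_j)\in Q$.

The operation $\Sigma_0$ commutes with faces and is invariant under fixed orientation preserving diffeomorphisms of $\R^{p+1}$. It is additive on products of two sequences which are supported over disjoint fixed compact subsets of $\R^{p+1}$. Translation in $t$ is smooth on $\R P^1$, so
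\begin{equation}\label{shift}
\Sigma_0(\sigma_j)=[\sigma_1]+\Sigma_0(\sigma_{j+1}).
\end{equation}

\begin{lemma}\label{conj}
Let $(\sigma_j)$ be a rapid sequence of cubes of $\cK(\R^p)$, trivial outside a fixed ball, and let $g_j^v$ be a tempered isotopy. Then $\Sigma_0((g^1_j)_*\sigma_j)=\Sigma_0(\sigma_j)$.
\end{lemma}

\begin{proof}
By \eqref{shift} we may discard finitely many terms. Translate in $s$ so that the $\sigma_j$ are supported in a compact subset of $-4<s<-3$. Choose $K=K_j$ with $b_K\in\Z$ such that $1/K$ and all $K^N\|\sigma_j\|_{C^r}$ are rapid. Let $\phi_K$ act on $\R^{p+1}$ through $s$, and put
\[G_j(y,s)=(g_j^{\beta(s)}y,s),\qquad\psi_j=G_j\phi_KG_j^{-1}.\]
Then
\[\psi_j(y,s)=\big(g_j^{\beta(\phi_Ks)}(g_j^{\beta(s)})^{-1}y,\ \phi_Ks\big).\]
By \eqref{small}, $\psi_j-\phi_\infty$ is rapid.

With $N=7+2b_K$, the map $\psi_j^N$ sends $(y,s)$ to $(g^1_jy,s+7)$ when $-4<s<-3$. The cubes $(\psi_j^i)_*\sigma_j$ have disjoint supports. Their product $R_j$ over $0\leq i<N$ is rapid by \eqref{time}, and
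\[R_j\cdot(\psi_j^N)_*\sigma_j=\sigma_j\cdot(\psi_j)_*R_j.\]
On each side the two factors are supported over disjoint fixed compact sets. It is therefore enough to show that $\Sigma_0((\psi_j)_*R_j)=\Sigma_0(R_j)$.

On the slab $j<t<j+1$, interpolate linearly between $\psi_j$, used on the support in $t$, and $\phi_\infty$, used near the ends. Use $\phi_\infty$ for all other $t$. Since $\psi_j-\phi_\infty$ is rapid, this defines an orientation preserving diffeomorphism of $\R^{p+1}\times\R P^1$ once finitely many $j$ have been discarded. It carries one infinite product to the other.
\end{proof}

\subsection{Sequences of chains}
Let $Y_j$ be covering spaces of $T^p=\R^p/\Z^p$, possibly disconnected, with the induced metric and orientation. Chains on different covering spaces are regarded as chains on the disjoint union, each cube being extended by the identity.

\begin{definition}
A sequence of chains $c_j$ of $\cK(Y_j)$ is \emph{rapid} if it has a tempered number of terms, counted with multiplicity, and its cubes are rapid. It \emph{vanishes uniformly} on a sequence of subsets if $c_j$ vanishes on each ball of radius $\delta_j$ centred in the $j$-th subset, for some $\delta_j>0$ with $1/\delta_j$ tempered. It is \emph{admissible} if it is rapid and vanishes uniformly outside a tempered number of unit balls.
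\end{definition}

\begin{proposition}\label{sum}
There is an additive map $\Sigma$ from admissible sequences to $Q$ with the following properties.
\begin{enumerate}
\item $\Sigma$ kills sequences which vanish uniformly everywhere.
\item $\Sigma$ commutes with $\partial$ and is invariant under tempered orientation preserving diffeomorphisms.
\item $\Sigma(c_j)=\int c_1+\Sigma(c_{j+1})$.
\item Lemma \ref{unfold} holds for $\Sigma$, provided that $\lambda$ is tempered and differs from $\lambda\circ\omega$ on a bounded number of sheets over each small ball.
\end{enumerate}
\end{proposition}

\begin{proof}
In the first three steps $Y_j=\R^p$ and all cubes are trivial outside a fixed ball.

\smallskip
\emph{Step 1: definition.} Suppose that $c_j$ is a sum of cubes with positive signs. Choose a tempered integer $L=L_j$ at least equal to the number of terms. Rescale and translate the terms into distinct balls of radius $1/(3L)$ with centres $(i/L,0,\dots,0)$, $1\leq i\leq L$. Their product is a rapid sequence of cubes, and we apply $\Sigma_0$.

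Any two such arrangements differ by a tempered isotopy. To see this, first shrink all the balls about their centres to a common much smaller radius, which takes $O(\log j)$ halvings. A shear $y_2\mapsto y_2+f(y_1)$ then lifts each ball to the height given by its desired first coordinate. A shear in $y_1$ gives it that first coordinate, and a third shear brings it down. The functions $f$ are bounded and tempered. We realize the shears by flowing for time $f$ along fixed compactly supported vector fields.

By Lemma \ref{conj} the result is independent of the arrangement. It is additive, because two collections can be placed over $[0,1/3]$ and $[2/3,1]$. So it extends to chains with signs. It kills degenerate cubes, as we see after sorting them by the direction of degeneracy. It commutes with $\partial$, satisfies (3), and agrees with $\Sigma_0$ on sequences of single cubes.

\smallskip
\emph{Step 2: one term at a time.} Suppose that $c_j=\sum_{i\leq j^C}c_{j,i}$, where each $c_{j,i}$ has a bounded number of rapid terms. List the $c_{j,i}$ lexicographically as a single sequence $c'_l$. Put
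\[D_l=\sum_{j\leq l}c_j-\sum_{l'\leq l}c'_{l'},\qquad D_0=0.\]
Then $D_l$ is the sum of a tempered number of the $c_{j,i}$, all with $j^{C+1}\geq l$. So $D$ is rapid. Since $c_l-c'_l=D_l-D_{l-1}$, property (3) gives $\Sigma c=\Sigma c'$. Hence $\Sigma$ kills a tempered sum of relations of a given kind as soon as it kills sequences of single relations of that kind.

\smallskip
\emph{Step 3: the two kinds of relation.} By Step 2 and Lemma \ref{conj}, each term of a chain may be moved by its own tempered isotopy.

This includes any tempered orientation preserving embedding of a ball of radius $\delta_j$ into a fixed ball, provided that $\delta_j$ is a sufficiently high power of $1/(j+1)$. Indeed, such an embedding is a composite of translations, a linear map, and a map tangent to the identity. The last can be cut off at scale $\delta_j$. The linear map is a product of $O(\log j)$ elements of a fixed small neighbourhood of the identity in $GL_p(\R)$.

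Next take a partition with tempered functions and a tempered number of terms. Arrange that $\rho_i-\rho_{i-1}$ is supported in a ball of radius $\delta_j$. Let $\chi_i$ equal $1$ on the concentric ball of radius $2\delta_j$ and be supported in that of radius $3\delta_j$. Here $\delta_j$ is a power of $2$ with $1/\delta_j$ tempered.

For a single cube, \eqref{four} consists of four cubes. They cancel in pairs on the ball of radius $2\delta_j$, and in other pairs outside the closed ball of radius $\delta_j$. A translation followed by $O(\log j)$ doublings takes these two balls to fixed balls. The four infinite products defining $\Sigma_0$ then form a locally zero chain.

By Step 2 it follows that $\Sigma c=\Sigma(\sum P_ic)$. If $c$ vanishes uniformly everywhere and $\delta_j$ is small enough, all $P_ic$ are zero. This proves (1).

\smallskip
\emph{Step 4: general $Y_j$.} Choose a partition as in Step 3, translate each $P_ic$ to the origin of $\R^p$, and apply $\Sigma$ to the sum. The proofs of Lemmas \ref{integral} and \ref{unfold} use only two facts: locally zero chains are killed, and charts may be changed on small balls. Step 3 supplies the uniform versions of both. All partitions in those proofs can be taken of the above tempered form, and the locally zero chains occurring there then vanish uniformly. So the same proofs show that the definition is independent of choices and that (1), (2) and (4) hold. Property (3) follows from Step 1.
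\end{proof}

\section{Approximation by ridge simplices}\label{s4}

In this section we work in the group $\cK(T^p)$, with all supports in a fixed compact set. The torus $T^p$ acts on this group by translations. A \emph{simplex} is a tuple $(g_0,\dots,g_q)$ modulo right multiplication. Its \emph{edges} are the elements $g_ig_l^{-1}$. If the edges are $C^1$-close to the identity, the tuple spans the smooth simplex $\sum t_ig_i$. We write $O(\eta)$ for a bound $C_r\eta$ in each $C^r$ norm.

\begin{definition}
Let $\mathcal A$ be the complex of sequences of simplicial chains $c_j$, defined for large $j$, which have a tempered number of terms and whose edges are $\id+O(j^{-\alpha})$ for some $\alpha>0$.

Such a sequence lies in the \emph{ridge subcomplex} $\mathcal R$ if each of its simplices has a subspace $\Lambda\subset\R^p$, spanned by at most $k+1$ integer vectors of tempered length, with the following property: the derivatives $\partial_eg$ of the edges along the unit vectors $e\perp\Lambda$ are rapid.
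\end{definition}

\begin{proposition}\label{ridge}
The inclusion $\mathcal R\to\mathcal A$ induces an isomorphism on $H_k$.
\end{proposition}

\begin{proof}
Fix finitely many elements of $\mathcal A$ of degree at most $k+1$, with edges $\id+O(\delta)$, where $\delta=j^{-\alpha}$. On their simplices and faces we shall construct operators $R$ and $h$ with values in $\mathcal A$ such that
\begin{equation}\label{Rh}
\partial R=R\partial,\qquad1-R=\partial h+h\partial.
\end{equation}
The values of $R$ will lie in $\mathcal R$, and $h$ will take the given ridge chains to ridge chains. This suffices. A cycle $z$ is homologous to $Rz$. If a ridge cycle $z$ equals $\partial b$, then $z=\partial(Rb+hz)$.

Fix an integer $B\geq2$, and let $M\geq2$ be a large integer. Exponents $C$ may depend on $B,k,p$, but not on $M$.

\smallskip
\emph{Step 1: nilpotent models.} For $q\leq k+1$ let $E_q$ be the space of real trigonometric polynomials on $T^p$ with frequencies $|\nu|_\infty\leq B^{k+1-q}M$. Let $D_q\in E_q$ be the Dirichlet kernel. Let $\mathfrak n_q$ be the free Lie algebra on $q$ copies of $E_q$, modulo brackets of length at least $B$. Put $N_q=\exp\mathfrak n_q$. Put $\gamma_0=1$, and let $\gamma_i$ be the exponential of the $i$-th copy of $D_q$.

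The torus acts on $N_q$. Suppose that an element $X$ of a representation of $T^p$ has only frequencies occurring in $E_q$. Then $f\mapsto f*X$ is the unique equivariant map on $E_q$ which sends $D_q$ to $X$. Every frequency of $\mathfrak n_q$ occurs in $E_{q'}$ for $q'<q$. Hence each face $F=\{i_0<\dots<i_{q'}\}$ of $\{0,\dots,q\}$ determines a unique equivariant Lie group homomorphism
\[\varphi_F\colon N_{q'}\to N_q,\qquad\varphi_F(\gamma_l)=\gamma_{i_l}\gamma_{i_0}^{-1}.\]
The maps $\iota_F(\gamma)=\varphi_F(\gamma)\gamma_{i_0}$ are compatible with composition of face inclusions.

Let $V_q=\coprod_FN_{\dim F}$, mapped to $N_q$ by the $\iota_F$. The sets $V_q$ are functorial for face inclusions. The \emph{rank} of a tuple in $N_q$ is the dimension of the span of the frequencies of the logarithms of its edges. The rank of a tuple in $V_q$ is that of its image.

By Lemma \ref{nil}, reduced cycles of degree at most $k$ made of tuples of rank at most $k+1$ in $N_q$ can be filled by such tuples, with polynomial control. The same holds in $V_q$. Indeed, the prism between a tuple and its image in the summand $N_q\subset V_q$ does not increase the rank.

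So we can choose inductively a $q$-chain $R_q$ in $V_q$, made of tuples of rank at most $k+1$, whose boundary is the alternating sum of the copies of $R_{q-1}$ on the faces. Here $R_0$ is the point $V_0$. By coning we also choose chains $h_q$ in $V_q$ which give a chain homotopy between the $R_q$ and the tuples of vertices. All these chains have at most $M^C$ terms, and the logarithms of their entries have norm at most $M^C$.

\smallskip
\emph{Step 2: evaluation.} Let $\mathfrak g$ be the Lie algebra of $\cK(T^p)$. It consists of vector fields in $x$ depending on the other variables, and $\exp$ is the time one flow. For $X,X'=O(\delta)$, Taylor's formula in a scaling parameter shows that the Campbell--Hausdorff formula, truncated before length $B$, holds up to $O(\delta^B)$.

For $g=\id+O(\delta)$, start from $X=g-\id$ and apply $X\mapsto X+g-\exp X$ a total of $B$ times. Each step gains a factor $\delta$. The result $\log_Bg$ satisfies $\exp\log_Bg=g+O(\delta^B)$. Likewise $\log_B\exp X=X+O(\delta^B)$, and $\log_B$ is Lipschitz with a fixed loss of derivatives.

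For a simplex $\sigma=(g_0,\dots,g_q)$, send $f$ in the $i$-th copy of $E_q$ to $f*\log_B(g_ig_0^{-1})$. Extend by brackets of length less than $B$. This gives an equivariant linear map $\lambda_\sigma\colon\mathfrak n_q\to\mathfrak g$. Put
\[e_\sigma(\gamma)=\exp\lambda_\sigma(\log\gamma).\]
Take $M=\lfloor j^\kappa\rfloor$ with $\kappa>0$ small. Fourier tails beyond $M$ are then $O(\delta^B)$. For elements with logarithms of norm at most $M^C$, and after increasing $C$, we have $e_\sigma(\gamma)=\id+O(M^C\delta)$. Modulo $O(M^C\delta^B)$ we have
\begin{equation}\label{ev}
e_\sigma(\gamma\gamma')\equiv e_\sigma(\gamma)e_\sigma(\gamma'),\qquad e_\sigma(\gamma_i)\equiv g_ig_0^{-1},\qquad e_\sigma\varphi_F\equiv e_{\sigma|F}.
\end{equation}
The first congruence holds because $\lambda_\sigma$ preserves brackets up to terms of length at least $B$. The second uses the estimate for Fourier tails. These two imply
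\[\lambda_\sigma\log(\gamma_{i_l}\gamma_{i_0}^{-1})\equiv\log_B(g_{i_l}g_{i_0}^{-1}).\]
Convolving with $f$ and taking brackets gives the third.

Evaluate an element $(F,\gamma)$ of $V_q$ as $e_{\sigma|F}(\gamma)g_{i_0}$. This rule commutes exactly with faces and with right multiplication, and it sends the vertices to the $g_i$. Applied to $R_q$ and $h_q$, it defines operators $R$ and $h$ which satisfy \eqref{Rh} exactly.

\smallskip
\emph{Step 3: estimates.} By \eqref{ev}, the value of $(F,\gamma)$ is congruent to $e_\sigma(\iota_F\gamma)g_0$. So each edge of a simplex of $R\sigma$ is congruent to $e_\sigma$ of an edge of a tuple of rank at most $k+1$. Let $\Lambda$ be the span of the frequencies of that tuple. Since $e_\sigma$ is equivariant, $\partial_e$ of the edge is $O(M^C\delta^B)$ for unit vectors $e\perp\Lambda$.

The edges of $h\sigma$ are obtained from those of $\sigma$ by flows, compositions, inversions, brackets and convolutions. There are at most $M^C$ summands and the depth is bounded. All these operations commute with translations. So their derivatives along $e$ are rapid whenever those of the edges of $\sigma$ are.

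Choose $\kappa=\kappa(B)$ so small that all the factors $M^C$ are at most $\min(j,\delta^{-1/2})$. For each $B$ the following then hold, in the $C^B$ norm, for all large $j$. There are at most $j$ new terms per simplex, the frequencies have length at most $j$, and the edges are within $\delta^{1/3}$ of the identity. The transverse derivatives in $R\sigma$ are at most $\delta^{B-1}$. For the given ridge simplices $\sigma$, those in $h\sigma$ are at most $j^{-B}$. Now let $B=B(j)$ tend to infinity sufficiently slowly.
\end{proof}

\begin{corollary}\label{tower}
For every $k$-cycle $z$ of $\cK(T^p)$ there are $(x_j),(w_j)\in\mathcal R$ such that, for large $j$, the chain $x_j$ is a cycle homologous to $z$ and $\partial w_j=x_j-x_{j+1}$.
\end{corollary}

\begin{proof}
Represent $z$ by smooth simplices. Subdivide barycentrically $\lceil\log j\rceil$ times and replace each simplex by its tuple of vertices. The resulting cycles $z_j$ form an element of $\mathcal A$. For large $j$ the linear homotopy shows that $z_j$ is homologous to $z$. The usual subdivision homotopy shows that $(z_j-z_{j+1})$ bounds in $\mathcal A$.

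Choose a ridge cycle $(x_j)$ homologous to $(z_j)$. Then $(x_j-x_{j+1})$ bounds in $\mathcal A$, and hence in $\mathcal R$.
\end{proof}

\section{Vanishing of the local classes}\label{s5}

\subsection{Unrolling a cube}
A \emph{label} is a pair $(\theta_a,\beta_a)$, indexed by an integer $a$. Here $\theta_a\in\Z^p$ is regarded as a map $T^p\to\R/\Z$. The function $\beta_a\colon\R\to I$ is smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. A \emph{labelled cube} is a cube $\sigma\colon I^J\to\cK(T^p)$ whose coordinates are indexed by a finite set $J$ of labels, in increasing order. Faces keep the remaining labels. Put
\[Y_J=\{(y,v)\in T^p\times\R^J:\ \theta_a(y)\equiv v_a\bmod1\ \text{ for }a\in J\}.\]
This is a covering space of $T^p$ with deck group $\Z^J$. Define a cube on it by
\[(T\sigma)(u)(y,v)=\sigma\Big(\big(\beta_a(v_a+u_a)\big)_{a\in J}\Big)(y).\]
It is degenerate wherever some $|v_a|$ is large, so it has compact support as a chain. It is degenerate if $\sigma$ is.

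\begin{lemma}\label{chainmap}
We have $\partial\int T\sigma=\int T\partial\sigma$.
\end{lemma}

\begin{proof}
Both sides are zero if $|J|=1$. Otherwise fix $a\in J$. Let $\omega$ be the deck transformation $v_a\mapsto v_a+1$ of $\pr\colon Y_J\to Y_{J\setminus a}$, and put $f=d^0_aT\sigma$. Then $d^1_aT\sigma=\omega^*f$. Also $f=\pr^*Td^1_a\sigma$ for $v_a\gg0$, and $f=\pr^*Td^0_a\sigma$ for $v_a\ll0$.

Choose functions $\lambda_\pm(v_a)$ which rise from $0$ to $1$ inside these two regions, and write
\[f=f^{\lambda_+}+(f^{\lambda_-}-f^{\lambda_+})+(f-f^{\lambda_-}).\]
The middle term has compact support, so it contributes nothing to $\int(\omega^*f-f)$. By Lemma \ref{unfold}, the first term contributes $\int Td^1_a\sigma$ and the last contributes $-\int Td^0_a\sigma$. Sum over $a$ with signs.
\end{proof}

Now consider a sequence with a tempered number of labelled cubes at each stage, all bounded in $C^\infty$. Suppose that each coordinate $a$ of each cube also carries a vector $e_a\in\R^p$, which is kept on passing to faces. Assume the following.
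\begin{enumerate}
\item[(a)] The $\theta_a$ and $e_a$ are tempered, and $\theta_b(e_a)=\delta_{ab}$ for $a,b\in J$.
\item[(b)] $\beta_a=\beta\circ\tau_{K_a}^{-1}$, in the notation of \S\ref{slow}, and $1/K_a$ is rapid.
\item[(c)] $K_b^N\partial_{e_a}\sigma$ is rapid for all $N$ and all $a,b\in J$.
\end{enumerate}
By (a), the formula
\[\Theta(y,v)=\Big(y+\sum_a(\tau_{K_a}(v_a)-v_a)e_a,\ \big(\tau_{K_a}(v_a)\big)_a\Big)\]
defines an orientation preserving diffeomorphism of $Y_J$. Put $\tilde T\sigma=\Theta^*T\sigma$. Then $\int\tilde T\sigma=\int T\sigma$.

\begin{lemma}\label{rapid}
Under these assumptions $\tilde T\sigma$ is admissible, and $\partial\Sigma\tilde T\sigma=\Sigma\tilde T\partial\sigma$.
\end{lemma}

\begin{proof}
Let $\Xi(u,u',y)=\sigma(u')(y)\,\sigma(u)(y)^{-1}$. It is bounded in $C^\infty$ and equals the identity when $u=u'$. The normalized cube $\tilde T\sigma$ is
\[\Xi\Big(\big(\beta(v_a)\big)_a,\ \big(\beta(\phi^{u_a}_{K_a}v_a)\big)_a,\ y+\sum_a(\tau_{K_a}(v_a)-v_a)e_a\Big).\]
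Differentiate it any number of times. A term in which a derivative falls on some $\tau_{K_a}$ contains a derivative of $\partial_{e_a}\Xi$, multiplied by powers of the $K_b$ and by tempered factors. It is rapid by (c).

The remaining terms add up to the derivative computed with the shift $\sum(\tau_{K_a}(v_a)-v_a)e_a$ held constant. By \eqref{small} the first two arguments of $\Xi$ differ by $O(\max_a1/K_a)$, up to tempered factors. So this part is rapid by (b).

The cube is degenerate where some $|v_a|\geq3$. The complementary region is covered by a tempered number of unit balls. This proves admissibility.

For the second assertion we repeat the proof of Lemma \ref{chainmap} after pulling back by $\Theta$, using Proposition \ref{sum}. The map $\Theta^{-1}\omega\Theta$ replaces $v_a$ by $\phi_{K_a}v_a$ and adds $(\phi_{K_a}v_a-v_a-1)e_a$ to $y$. It is tempered, and it equals $\omega$ for $|v_a|\geq3$.

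Where $\pm v_a\geq2$, the map $\Theta$ covers the corresponding map of $Y_{J\setminus a}$ composed with translation by $\pm b_{K_a}e_a$. This translation is an isometry of $Y_{J\setminus a}$, because $\theta_b(e_a)=0$ for $b\neq a$. So we may take fixed functions $\lambda_\pm$, rising near $v_a=\pm6$. Every step of the earlier proof is then one of the properties in Proposition \ref{sum}.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
After conjugating, we may assume that the cubes of the cycle $z$ are trivial outside $(0,1)^d$. We regard $z$ as a cycle of $\cK(T^p)$. Take $(x_j)$ and $(w_j)$ from Corollary \ref{tower}. By the simplices of \emph{stage} $j$ we mean those of $x_j$, $x_{j+1}$ and $w_j$, together with their faces. Each has a ridge subspace $\Lambda$ of dimension at most $k+1$.

\smallskip
\emph{Choice of labels.} Put $c=k+1$. For $b=1,2,\dots$ choose $\theta_b\in\Z^p$ outside all the subspaces
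\[\Lambda+\operatorname{span}(\theta_{b-2c},\dots,\theta_{b-1}),\]
where $\Lambda$ belongs to a stage $j$ with $|j-b|\leq2c+1$. Terms with nonpositive index are omitted. These subspaces are proper, since $k+1+2c<p$. Their number $L$ is tempered in $b$. They cannot cover the integer points of a box with $L+1$ points on each side, so $\theta_b$ can be chosen tempered.

Let $F$ be a simplex of a large stage $j$, and let $j<a\leq j+c+1$. The covectors $\theta_{a-c},\dots,\theta_{a+c}$ are linearly independent modulo the subspace $\Lambda$ of $F$. So there is a vector $e_a(F)$ with
\[e_a(F)\perp\Lambda,\qquad\theta_b(e_a(F))=\delta_{ab}\quad\text{for }|b-a|\leq c.\]
By Cramer's rule it can be taken tempered. If $F$ occurs at several stages for which $a$ is allowed, we use one of them, so that $e_a(F)$ depends only on $a$ and $F$.

The derivatives along $e_a(F)$ of the edges of $F$ are rapid in $a$. Choose $K_a$ such that $1/K_a$ is rapid and these derivatives remain rapid after multiplication by any power of any $K_b$ with $|b-a|\leq c$. Put $\beta_a=\beta\circ\tau_{K_a}^{-1}$.

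\smallskip
\emph{From simplices to labelled cubes.} For a finite set $W$ of labels, the appendix defines a complex $D^W(\Delta^q)$. Its generators are smooth maps $\kappa\colon I^J\to\Delta^q$, where $J\subset W$, together with faces $F_a$, $a\in J$, each containing the image of $\kappa$. By Lemma \ref{colour} it is acyclic in degrees less than $|W|$.

The method of acyclic models gives a chain map $\Phi_W$ from simplicial chains to these complexes, in degrees at most $k+1$, whenever $|W|=c$. It is natural for face inclusions. For two such sets $W,W'$ it also gives a natural homotopy between $\Phi_W$ and $\Phi_{W'}$ in $D^{W\cup W'}$, in degrees at most $k$.

Make these choices once for $\{1,\dots,c\}$ and $\{2,\dots,c+1\}$, the second map being the translate of the first. Translating the labels by $j$ gives chain maps $\Phi_j$ with labels $j+1,\dots,j+c$, and homotopies $\Psi_j$ with
\[\Phi_j-\Phi_{j+1}=\partial\Psi_j+\Psi_j\partial.\]
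Only finitely many maps $\kappa$ are involved.

Evaluate on a simplex of stage $j$ by composing $\kappa$ with the affine simplex, and attach to the coordinate $a$ the vector $e_a(F_a)$. The resulting cube depends only on the vertices common to all the $F_a$. Hence conditions (a), (b) and (c) hold. As an identity of labelled cubes with vectors,
\[\partial(\Phi_jw_j+\Psi_jx_{j+1})=\Phi_jx_j-\Phi_{j+1}x_{j+1}.\]
Start all sequences at a large index $j_0$. By Lemma \ref{rapid} and Proposition \ref{sum}(3),
\[\partial\,\Sigma\big(\tilde T(\Phi_jw_j+\Psi_jx_{j+1})\big)=\Sigma(\tilde T\Phi_jx_j)-\Sigma(\tilde T\Phi_{j+1}x_{j+1})=\int T\Phi_{j_0}x_{j_0}.\]

\smallskip
\emph{Identification of the first term.} Add a set $W'$ of $c$ labels with nonpositive indices. For these let $\theta_a=0$, and let $\beta_a$ rise from $0$ to $1$ within $I$. The map $\int T$ does not involve the vectors $e_a$. By Lemma \ref{chainmap} and the homotopy between $\Phi_{j_0}$ and $\Phi_{W'}$, the cycle $\int T\Phi_{j_0}x_{j_0}$ is homologous to $\int T\Phi_{W'}x_{j_0}$.

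For $J\subset W'$ we have $Y_J=T^p\times\Z^J$. The cube $T\sigma$ is a reparametrization of $\sigma$ on the component $v=0$, and it is degenerate on all the others. Thus $T\Phi_{W'}$ is a natural chain map from simplicial to cubical chains on $T^p$. It is naturally homotopic to the standard one. Hence $\int T\Phi_{W'}x_{j_0}$ is homologous to $\int z$, and $z$ bounds in $Q$.\qed

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{acyclic}]
Put $n_k=2k^2+8k$, so that $n_k=n_{k-1}+k+(3k+6)$. There is nothing to prove for $k=0$. Assume the theorem for $k-1$, and let $n\geq n_k$.

Put $m=n_{k-1}+k$ and $d=n-m\geq3k+6$. By Proposition \ref{reduce} it suffices to consider a $k$-cycle of $G(m,\R^d\times Z)$, up to a permutation of the coordinates. By Theorem \ref{local} it bounds in $Q$. By Proposition \ref{compare} it bounds in $C_*(G(n,Z))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
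Take $Z$ to be a point. By \eqref{MT}, the reduced homology of $\Omega^n\BG_n$ vanishes in degrees at most $k$. A loop space has abelian fundamental group, so Hurewicz's theorem shows that $\Omega^n\BG_n$ is $k$-connected. Since $\BG_n$ is $n$-connected \cite{H1}, it is $(n+k)$-connected.

The space of sections of a fibration with this fibre over an $n$-manifold is $k$-connected. So the reduced homology of $\overline B\Diff(X)$ vanishes in degrees at most $k$. This space is the homotopy fibre of the map between the Borel constructions of $M$ for $\Diff(X)^\delta$ and for $\Diff(X)$. The Serre spectral sequence gives part (2) of both statements. The case of $\Diff_c(\R^n)$ is the same.

Finally, $H^i(BO(n);\R)\to H^i(\mathfrak a_n,O(n))$ is an isomorphism for $i\leq2n$. Its composite with the Gelfand--Fuks map is induced by $B\Gamma_n\to BO(n)$; see \cite{BH,H2}. By what we have proved, that composite is an isomorphism for $i\leq n+k$.
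\end{proof}

\appendix
\section{Two acyclicity lemmas}

\subsection{Nilpotent groups}
Let $N=N_q$ be one of the groups in the proof of Proposition \ref{ridge}. Give its Lie algebra the invariant Euclidean norm induced from the tensor algebra. The \emph{size} of a chain is the maximum of $M$, the number of its terms, and the norms of the logarithms of its entries. A construction is \emph{polynomial} if it takes size $L$ to size at most $L^C$, with $C$ depending only on $B,k,p$. Products, inverses and projections onto frequency components are polynomial. The number of frequencies is at most $M^C$.

\begin{lemma}\label{nil}
A reduced cycle of degree at most $k$ in the complex of tuples of elements of $N$, made of tuples of rank at most $k+1$, bounds a chain of tuples of rank at most $k+1$. The filling is polynomial.
\end{lemma}

\begin{proof}
For a subspace $\Lambda\subset\R^p$, let $N_\Lambda$ be the subgroup of elements whose logarithms have frequencies in $\Lambda$. We construct a free resolution $P$ of $\Z$ by right $\Z N$-modules with the following properties, in degrees at most $k+2$.
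\begin{enumerate}
\item Each basis element $b$ of degree $i$ has a subspace $\Lambda(b)$ of dimension at most $i$.
\item For every $\Lambda$, the group $P_\Lambda=\bigoplus_{\Lambda(b)\subset\Lambda}b\,\Z N_\Lambda$ is a subcomplex and a resolution of $\Z$.
\item The differential and the filling of cycles in $P_\Lambda$ are polynomial.
\end{enumerate}
Basis elements will be tensors of bar symbols, and their entries count towards the size.

Let $N^a$ be the lower central series and let $V=N^a/N^{a+1}$. It is the direct sum of its isotypic components $V_\nu$, where $\nu$ is taken up to sign. Let $A$ be the tensor product of the normalized bar resolutions of the $V_\nu$. For a basis tensor $b$, let $\Lambda(b)$ be spanned by the $\nu$ whose factors have positive degree. The usual contraction of a tensor product is a sum with one term for each factor, and it preserves each $A_\Lambda$. So $A$ has properties (1)--(3) for $V$.

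Suppose that $P'$ has been constructed for $N^{a+1}$. We apply Wall's construction \cite{Wa}. Let $P_{i,*}$ be the direct sum, over the basis of $A_i$, of copies of $P'\otimes_{\Z N^{a+1}}\Z N^a$. Its basis elements are pairs $b\otimes b'$, and we put $\Lambda(b\otimes b')=\Lambda(b)+\Lambda(b')$. With the differential $d_0$ of $P'$, it resolves $A_i$. Its $\Lambda$-part resolves $(A_i)_\Lambda$, with polynomial fillings.

Wall constructs module maps $d_l\colon P_{i,i'}\to P_{i-l,i'+l-1}$ such that $d_1$ covers the differential of $A$ and $\sum_ld_l$ has square zero. On a basis element each $d_l$ is defined recursively. It is either a lift from $A$ or a $d_0$-preimage of a $d_0$-cycle made from values already defined. The element to be lifted or filled lies in the $\Lambda(b\otimes b')$-part, and we lift or fill it there. Lifts are made with the exponential map.

To fill a cycle of the total complex in the $\Lambda$-part, first fill its image in $A_\Lambda$. Then remove its components in order of decreasing $i$ by taking $d_0$-preimages. In bounded degree both procedures have a bounded number of steps, so they are polynomial. Descending induction on $a$ gives $P$.

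Let $C$ be the complex of tuples in $N$. Construct equivariant chain maps $f\colon C\to P$ and $g\colon P\to C$, and an equivariant homotopy $h$ from $gf$ to the identity, by induction on the generators. Normalize each tuple to begin with $1$. Fill each cycle inside the $\Lambda$-part, for the least $\Lambda$ whose part contains the generator. In $C$ we fill by coning.

All three maps are polynomial. The homotopy $h$ does not increase rank, and $g(P_i)$ consists of tuples of rank at most $i$. For a cycle $z$ as in the statement, choose $b\in P$ with $\partial b=fz$. Then $z=\partial(gb+hz)$ is the required filling.
\end{proof}

\subsection{Labelled cubes}
Let $W$ be a finite ordered set. The complex $D^W(\Delta^q)$ is generated by the triples $(J,(F_a)_{a\in J},\kappa)$. Here $J\subset W$, the map $\kappa\colon I^J\to\Delta^q$ is smooth, and each $F_a$ is a face of $\Delta^q$ containing the image of $\kappa$. The degree is $|J|$. Generators with degenerate $\kappa$ are set to zero. The boundary is the cubical one, and a face in direction $a$ forgets $a$ and $F_a$.

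\begin{lemma}\label{colour}
The reduced homology of $D^W(\Delta^q)$ vanishes in degrees less than $|W|$.
\end{lemma}

\begin{proof}
Let $W=\{1,\dots,c\}$. First let $X$ be a convex set of the form $C^\infty(I^l,F)$, with $F$ a simplex, and let $E$ be a nonempty set. Define $D^c(X;E)$ in the same way, with arbitrary elements of $E$ in place of the $F_a$. We claim that its reduced homology vanishes in degrees less than $c$. This is clear for $c=0$.

The inclusion $D^{c-1}(X;E)\to D^c(X;E)$ is zero on reduced homology, by coning to a point with the last label. The quotient is a direct sum, indexed by $E$, of copies of
\[D^{c-1}(C^\infty(I,X);E)\big/D^{c-1}(X;E),\]
shifted up by one. The constant paths are a retract of all paths. So by induction this shifted complex has no homology in degrees less than $c$. The claim follows.

Forget the labels and the elements of $E$, and consider the cone of the resulting map to ordinary cubical chains. For a simplex $F$, the claim says that this cone has no homology in degrees at most $c$. By the Mayer--Vietoris sequence, the same holds for the sum of these complexes over any union of faces. It therefore holds for the pair $(F,\partial F)$.

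Now filter $D^W(\Delta^q)$ by the dimension of the least face $F$ containing the image of $\kappa$. The graded pieces are the relative complexes of the pairs $(F,\partial F)$, with $E$ the set of faces containing $F$. Hence the cone of the forgetful map on $D^W(\Delta^q)$ has no homology in degrees at most $c$. Since $\Delta^q$ is contractible, the lemma follows.
\end{proof}

\end{document}
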